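\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\tU}{\tilde U}
\newcommand{\bU}{\bar U}
\newcommand{\tG}{\tilde G}
\newcommand{\bG}{\bar G}
\newcommand{\bM}{\bar M}
\newcommand{\jx}{\langle\xi\rangle}
\newcommand{\head}[1]{\bigskip\noindent\underline{\bf #1}\par\medskip}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\title{Stability of Contact and Rarefaction Waves of Arbitrary Strength for the Boltzmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

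\begin{abstract}
For the hard-sphere Boltzmann equation with slab symmetry, we prove that every pattern formed by a viscous contact wave and up to two rarefaction waves is asymptotically stable, whatever the strengths of the waves. In particular, the ratio of the temperatures at $\pm\infty$ is arbitrary. The pattern is initially wide and the perturbation is small in $H^1$, with no condition on its integrals. The proof treats the contact layer as a low Mach number flow whose Mach number decreases in time. Two limits of small Knudsen number follow, both global in time and for arbitrary strength. One leads to shock-free Riemann solutions of the Euler equations, and the other to the nonlinear diffusive wave and its thermal creep velocity.

\medskip
Keywords: Boltzmann equation, contact wave, rarefaction wave, large amplitude, low Mach limit, thermal creep

\medskip
AMS: 35Q20, 35B35, 35B40, 76P05
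\end{abstract}

\tableofcontents

\section{Introduction}

A gas of hard spheres with slab symmetry is described by
\begin{equation}\label{BE}
F_t+\xi_1F_X=Q(F,F),\qquad t>0,\ X\in\R,\ \xi\in\R^3 .
\end{equation}
We write the collision operator in the symmetric form $Q=Q^+-Q^-$, where
\[
Q^+(f,g)=\frac12\iint|(\xi-\xi_*)\cdot\Omega|\,(f'g'_*+f'_*g')\,d\Omega d\xi_*,\qquad
Q^-(f,g)=\frac12\big(f\nu[g]+g\nu[f]\big).
\]
Here $\nu[f]=\iint|(\xi-\xi_*)\cdot\Omega|f_*\,d\Omega d\xi_*$, $\Omega\in\mathbb S^2$, and primes denote evaluation at the velocities after collision. The density, velocity and temperature are given by $(\rho,\rho u,3\rho\theta)=\int(1,\xi,|\xi-u|^2)F\,d\xi$. Put $v=1/\rho$, $U=(v,u,\theta)$ and
\[
M_U=\frac{e^{-|\xi-u|^2/2\theta}}{v(2\pi\theta)^{3/2}},\qquad p=\frac\theta v,\qquad z=vp^{3/5},\qquad \lambda(p,z)=\sqrt{\tfrac53}\,p^{4/5}z^{-1/2}.
\]
Thus $\frac52\ln z$ is the entropy and $\lambda$ is the Lagrangian sound speed. In the mass coordinate, defined by $dx=\rho\,dX-\rho u_1dt$, equation \eqref{BE} becomes
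\begin{equation}\label{LB}
F_t+bF_x=Q(F,F),\qquad b=\frac{\xi_1-u_1}{v}.
\end{equation}
Following Liu, Yang and Yu \cite{LYY}, decompose $F=M_U+G$. The conservation laws read
\begin{equation}\label{fluid}
v_t=u_{1x},\qquad u_t+p_xe_1+\Sigma_x=0,\qquad z_t=-\tfrac25p^{-2/5}(q_x+\Sigma\cdot u_x),
\end{equation}
with the stress and heat flux
\[
\Pi=(\Sigma,q)=\ell_U(G):=\int(\xi_1-u_1)\big(\xi-u,\ \tfrac12|\xi-u|^2\big)G\,d\xi .
\]
The Chapman--Enskog approximation of $\Pi$ is
\begin{equation}\label{NS}
\Pi^{NS}=-\frac{\sqrt\theta}{v}\Big(\tfrac43\mu_0u_{1x},\ \mu_0u_{2x},\ \mu_0u_{3x},\ \kappa_0\theta_x\Big),
\end{equation}
where $\mu_0,\kappa_0>0$ are constants. We consider solutions with
\[
F\to M_{U_\pm}\quad\text{as }x\to\pm\infty,\qquad u_\pm=(u_{1\pm},0,0).
\]
For large time they are expected to approach a viscous version of the Riemann solution of the Euler equations. In it, the contact discontinuity is replaced by a self-similar diffusive wave.

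This expectation has been confirmed for weak waves. Liu and Yu \cite{LY} treated weak shock profiles. Liu, Yang, Yu and Zhao \cite{LYYZ} treated rarefaction waves of limited strength, with a ratio of extreme temperatures below $2$. Weak contact waves were shown to be stable by Huang and Yang \cite{HY} for perturbations of zero mass, and by Huang, Xin and Yang \cite{HXY} without that condition. Wang and Yu \cite{WY} obtained the stability of a composite of three weak waves. The Euler limit towards patterns containing a contact discontinuity was proved in \cite{HWY1,HWY2,HWWY1,CKK}, and the diffusive limit towards the diffusive wave in \cite{HWWY2}, always for small strength. Small temperature variation is also assumed for the steady ghost effect in \cite{EGMW}.

For the Navier--Stokes equations, weak contact waves were studied in \cite{HMX}, together with rarefaction waves in \cite{HLM}, and under large perturbations in \cite{HW,LL}. See \cite{Z} for strong contact waves with partly small data. Huang, Wang and Wang \cite{HWW} identified the diffusive wave as a low Mach limit of these equations. Their convergence is global in time for weak waves and local in time for strong ones.

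To our knowledge, the stability of a strong contact wave for the Boltzmann equation has been open. There are two obstacles. First, the entropy estimate contains a term of size $t^{-1}\int e^{-cx^2/t}|U-\bU|^2dx$, where $\bU$ is the wave. This term is critical for the scaling, and it has been absorbed by means of the smallness of the strength. Second, the kinetic energy method compares the local Maxwellian with a single global one, which restricts the ratio of the temperatures.

We remove the first obstacle by taking the viewpoint of \cite{HWW}. At time $t$ the Mach and Knudsen numbers of the contact layer are of order $t^{-1/2}$, so sound crosses the layer much faster than heat. In \cite{HWW}, as in \cite{HXY}, a large power of the temperature is used as a weight to produce an intrinsic dissipation of the acoustic components. A weight of this kind exists for every strength, and the dissipation it yields exceeds the critical term by a factor $t^{1/2}$. After the sound is filtered out, the other components obey scalar diffusion equations. We control these with explicit supersolutions, in a general relative entropy as in \cite{MMP}. For the second obstacle we use the smaller of the inverse local Maxwellian and a fixed, slowly growing Gaussian as the velocity weight. This is in the spirit of Caflisch's splitting \cite{C} and of the enlargement of spaces in \cite{GMM}.

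We next construct the wave pattern. Assume that the Riemann solution $U^E(x/t)$ joining $U_-$ to $U_+$ contains neither shocks nor vacuum. This means that, for some $u^m\in\R$,
\begin{equation}\label{H}
u_{1\pm}=u^m\pm\int_{p^m}^{p_\pm}\frac{dp}{\lambda(p,z_\pm)},\qquad 0<p^m\le\min\{p_-,p_+\}.
\end{equation}
Given $t_0\ge1$, set
\[
\tau=t+t_0,\qquad y=x/\sqrt\tau .
\]
At the constant pressure $p^m$, \eqref{fluid} and \eqref{NS} reduce to leading order to
\begin{equation}\label{diff}
z_t=k(\sqrt z)_{xx},\qquad k=\tfrac45\kappa_0(p^m)^{4/5}.
\end{equation}
For any $z_\pm>0$, this equation has a unique monotone self-similar solution $Z(y)$ with $Z(\pm\infty)=z_\pm$ \cite{AP,DP}. The associated velocity is $u^c=k(p^m)^{-3/5}(\sqrt Z)_x$.

The rarefaction waves are smoothed as in \cite{MN}. Let $w^\pm$ solve $w_t+ww_x=0$ with nondecreasing initial data of the form $c_1+c_2\tanh x$. The end values are $-\lambda(p_-,z_-)$ and $-\lambda(p^m,z_-)$ for $w^-$, and $\lambda(p^m,z_+)$ and $\lambda(p_+,z_+)$ for $w^+$. Define $p^{(\pm)}$ and $u^{(\pm)}$ by
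\[
\pm\lambda(p^{(\pm)},z_\pm)=w^\pm(\tau,x),\qquad u^{(\pm)}=u^m\pm\int_{p^m}^{p^{(\pm)}}\frac{dp}{\lambda(p,z_\pm)} .
\]
The profile $\bU$ is the state determined by
\begin{equation}\label{profile}
\bar p=p^{(-)}+p^{(+)}-p^m,\qquad \bar z=Z(y),\qquad \bar u=(u^{(-)}+u^{(+)}-u^m+u^c)e_1 ,
\end{equation}
and we write $\bM=M_{\bU}$. Any of the three waves may be absent.

\subsection{Main Results for Large Time}

Fix $a$ with $0<a<1/(4\max\theta_\pm)$. Let $Y_j=L^2(\jx^je^{2a|\xi|^2}d\xi)$, where $\jx=(1+|\xi|^2)^{1/2}$, and let $Y=Y_0$.

\begin{theorem}[Stability for Arbitrary Strength]\label{T1}
Let $U_\pm$ satisfy \eqref{H}. There are positive constants $\delta_0$, $T_0$ and $C$, depending only on $U_\pm$ and $a$, with the following property. If
\[
t_0\ge T_0,\qquad F_0\ge0,\qquad \|F_0-\bM(0)\|_{H^1(\R;Y)}\le\delta_0,
\]
then \eqref{LB} has a unique global solution with $F(0)=F_0$ and
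\[
F-\bM\in C([0,\infty);H^1(\R;Y))\cap L^2_{loc}([0,\infty);H^1(\R;Y_1)).
\]
The solution is nonnegative and satisfies
\begin{gather}
\sup_{t\ge0}\|F-\bM\|_{H^1(\R;Y)}\le C\big(\|F_0-\bM(0)\|_{H^1(\R;Y)}+t_0^{-1/4}\big),\label{bound}\\
\lim_{t\to\infty}\ \sup_{x\in\R}\|(F-\bM)(t,x)\|_Y=0.\label{conv}
\end{gather}
\end{theorem}

\begin{corollary}[Asymptotic Pattern]\label{C1}
Let $U^\sharp$ have the pressure and velocity of $U^E(x/t)$, and let $z^\sharp=Z(x/\sqrt t)$. Then $\sup_x\|F-M_{U^\sharp}\|_Y\to0$ as $t\to\infty$.
\end{corollary}

\begin{remark}
The strengths of the waves enter only through $\delta_0$, $T_0$ and $C$. The perturbation need not be integrable, and the local Maxwellian $F_0=\bM(0)$ is admissible.
\end{remark}

\begin{remark}
The pattern must be wide at $t=0$, and we obtain no rate in \eqref{conv}. For weak contact waves and localized data a rate is known \cite{HXY}. Shocks and jumps of the tangential velocity are not covered.
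\end{remark}

\subsection{Main Results for Small Knudsen Number}

Since $\delta_0$ and $C$ do not depend on $t_0$, Theorem \ref{T1} can be rescaled. The next two theorems remove the smallness of the strength from the limits studied in \cite{HWY1,HWY2} and \cite{HWWY2}, respectively. In the second one the velocity converges in a weaker sense than in \cite{HWWY2}.

\begin{theorem}[Euler Limit]\label{T2}
Assume \eqref{H}. For small $\eps>0$, the equation $F_t+bF_x=\eps^{-1}Q(F,F)$ has a global solution $F^\eps\ge0$ whose initial value is a local Maxwellian tending to $M_{U_\pm}$ for $\pm x>0$ as $\eps\to0$. For every $h>0$,
\[
\|F^\eps(t,x)-M_{U^E(x/t)}\|_Y\le C_h\,\eps^{1/5}\qquad\text{for }t\ge h,\ |x|\ge h\sqrt t .
\]
\end{theorem}

Now let $p_\pm=p^m$ and $u_\pm=0$, with $\theta_\pm>0$ arbitrary. The diffusive wave is
\[
\theta^D=(p^m)^{2/5}Z\Big(\frac{x}{\sqrt{1+t}}\Big),\qquad v^D=\frac{\theta^D}{p^m},\qquad u^D=\frac{2\kappa_0}{5}\frac{\theta^D_x}{\sqrt{\theta^D}} .
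\]

\begin{theorem}[Diffusive Limit and Thermal Creep]\label{T3}
For small $\eps>0$, the equation $\eps F_t+bF_x=\eps^{-1}Q(F,F)$ with initial value $M_{(v^D,\eps u^De_1,\theta^D)}|_{t=0}$ has a global solution $F^\eps\ge0$. If $u^\eps$ is its bulk velocity, then for some $c_0>0$
\begin{gather*}
\sup_{t\ge0,\,x\in\R}\|F^\eps-M_{(v^D,0,\theta^D)}\|_Y\le C\eps^{1/2},\\
\int_0^\infty\!\!\int_\R\frac{e^{-c_0x^2/(1+t)}}{1+t}\Big|\frac{u_1^\eps}{\eps}-u^D\Big|^2dxdt\le C\eps .
\end{gather*}
\end{theorem}

Theorem \ref{T1} is proved in Section 2. The corollary and the two limit theorems are deduced from it in Section 3.

\medskip
\noindent\textbf{Notations:} The norms of $Y_j$ and $L^2(\R;Y_j)$ are $|\cdot|_j$ and $\|\cdot\|_j$, and the index $0$ is omitted. For functions of $x$ alone, $\|\cdot\|$ is the $L^2$ norm. We write $A\ls B$ if $A\le CB$, with $C$ depending only on $U_\pm$ and $a$. A bar denotes a quantity of the profile, and a tilde the deviation from it, as in $\tilde p=p-\bar p$.

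\section{Large-time Behavior}

Fix a compact convex set $\mathcal K$ of states on which $v,\theta>0$ and $4a\theta<1$, and which contains a fixed neighborhood of the range of $\bU$ for all large $t_0$. This is possible because the waves are separated when $t_0$ is large, so that $\bar\theta\le\max\theta_\pm+o(1)$. All estimates below are uniform for $U\in\mathcal K$.

\head{The Collision Operator:}

Write
\[
L_Uf=-2Q(M_U,f)=\nu_Uf-K_Uf,\qquad \nu_U=\nu[M_U].
\]
Let $P_U$ be the orthogonal projection of $L^2(M_U^{-1}d\xi)$ onto $M_U\,{\rm span}\{1,\xi,|\xi|^2\}$. It depends on $f$ only through five moments, so it maps $Y_{-1}$ into $Y_1$. We call $f$ \emph{microscopic} if these moments vanish. This notion does not depend on $U$, and $Q(f,g)$ is always microscopic.

We use the following classical facts for hard spheres \cite{CIP,G}. The function $\nu_U$ is comparable to $\jx$, the operator $K_U$ is bounded and symmetric on $L^2(M_U^{-1})$, $L_UP_U=0$, and
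\begin{equation}\label{gap}
\int fL_Uf\,M_U^{-1}d\xi\ge c\int\jx\,|(I-P_U)f|^2M_U^{-1}d\xi .
\end{equation}
Moreover, $f\mapsto M_U^{-1/2}Q^+(M_U,M_U^{1/2}f)$ has the kernel
\begin{equation}\label{kernel}
\frac{C_U}{A}\exp\Big(-\frac{A^2+B^2}{8\theta}\Big),\qquad A=|\xi-\xi_*|,\quad AB=|\xi-u|^2-|\xi_*-u|^2 .
\end{equation}

\begin{lemma}\label{L1}
The operator $K_U$ is bounded on $Y$, and
\begin{equation}\label{bil}
|\nu[f]|\ls\jx|f|,\qquad |Q^\pm(f,g)|_{-1}\ls|f||g|_1+|f|_1|g| .
\end{equation}
\end{lemma}

\pf The estimate \eqref{bil} is standard \cite{GPS}, and we recall why it holds for every $a>0$. The bounds for $\nu[f]$ and $Q^-$ follow from Cauchy's inequality. For $Q^+$, let $\hat f$ and $\hat g$ be $f$ and $g$ multiplied by $e^{a|\xi|^2}$. Conservation of energy and Cauchy's inequality give
\[
\big(e^{a|\xi|^2}Q^+(f,g)\big)^2\ls\jx\iint|(\xi-\xi_*)\cdot\Omega|\,\big(\hat f'^2\hat g_*'^2+\hat f_*'^2\hat g'^2\big)\,d\Omega d\xi_* .
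\]
Divide by $\jx$, integrate in $\xi$, and exchange primed and unprimed variables.

Passing from $L^2(M_U^{-1})$ to $Y$ multiplies \eqref{kernel} by $\exp\big((a-\frac1{4\theta})AB+2au\cdot(\xi-\xi_*)\big)$. Since $|AB|\le\frac12(A^2+B^2)$, the product is at most $CA^{-1}e^{-aA^2/2+CA}$. This is an integrable function of $\xi-\xi_*$, so $Q^+(M_U,\cdot)$ is bounded on $Y$. So is the remaining part $M_U\nu[\cdot]$ of $K_U$. \epf

For $\Lambda\ge1$ we introduce the weight
\[
W=W_{U,\Lambda}=\min\{M_U^{-1},\ \Lambda e^{2a|\xi|^2}\}.
\]
Because $4a\theta<1$, the first entry is the smaller one only on a bounded set. Hence
\begin{equation}\label{W}
c\,e^{2a|\xi|^2}\le W\le\Lambda e^{2a|\xi|^2},\qquad|\nabla_U\ln W|\le C_\Lambda\quad\text{a.e.},
\end{equation}
with $c$ independent of $\Lambda$.

\begin{lemma}\label{L2}
There are constants $c,\Lambda_0>0$ and numbers $e_\Lambda$, tending to $0$ as $\Lambda\to\infty$, such that
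\begin{equation}\label{coer}
\int fL_Uf\,W\,d\xi\ge c\,|(I-P_U)f|_1^2-e_\Lambda|P_Uf|^2\qquad(f\in Y_1,\ \Lambda\ge\Lambda_0).
\end{equation}
The operator $L_U+P_U:Y_1\to Y_{-1}$ is an isomorphism, and its inverse is smooth in $U$.
\end{lemma}

\pf Denote by $(\cdot,\cdot)_W$ and $|\cdot|_W$ the product and norm of $L^2(Wd\xi)$. Split a function according to which entry of $W$ is smaller. Since $K_U$ is bounded for each of the two weights, we get $|K_Ug|_W\ls|g|_W$ uniformly in $\Lambda$.

We have $W=M_U^{-1}$ on a ball $|\xi|\le\varrho$, where $\varrho\to\infty$ as $\Lambda\to\infty$. Let $g=(I-P_U)f=g_1+g_2$, where $g_1$ is the restriction of $g$ to this ball. Then
\[
(L_Ug,g)_W=(L_Ug_1,g_1)_W+(\nu_Ug_2,g_2)_W-(K_Ug_2,g)_W-(K_Ug_1,g_2)_W .
\]
The moments of $g_1$ are the opposites of those of $g_2$, so they are $o(1)|g|$ as $\Lambda\to\infty$. By \eqref{gap}, the first two terms are therefore at least $c|\jx^{1/2}g|_W^2-o(1)|g|^2$. The last two are $O(\varrho^{-1/2})|\jx^{1/2}g|_W^2$.

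Next, $L_Ug$ is microscopic, so
\[
(L_Ug,P_Uf)_W=\int_{|\xi|>\varrho}L_Ug\;(W-M_U^{-1})P_Uf\,d\xi=o(1)\,|g|_1|P_Uf| .
\]
Here we used \eqref{bil} and the pointwise bound of $(W-M_U^{-1})P_Uf$ by $C\jx^2$ times the $Y$ norm of $P_Uf$. Together with \eqref{W}, these estimates prove \eqref{coer}.

Taking $\Lambda=\Lambda_0$ gives $|g|_1\ls|L_Ug|_{-1}$ for microscopic $g$. Thus $L_U+P_U$ is injective and has closed range. By \eqref{gap} the range contains $L^2(M_U^{-1})$, which is dense in $Y_{-1}$. Finally, $L_U+P_U$ is smooth in $U$ by \eqref{bil}, and hence so is its inverse. \epf

We write $L_U^{-1}$ for the inverse on microscopic functions, and set
\[
\mathcal X_U=\ell_UL_U^{-1}(I-P_U):Y_{-1}\to\R^4 .
\]
With $M=M_U$, formula \eqref{NS} is the identity $\Pi^{NS}=-\mathcal X_U(bM_x)$.

\head{Reformulation around the Profile:}

The function $\zeta=\sqrt Z$ solves $k\zeta''=-y\zeta\zeta'$. Hence $Z'$ never vanishes if $z_-\ne z_+$, and all derivatives of $Z$ are $O(e^{-2c_0y^2})$ for some $c_0>0$. Put
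\[
\omega=\tau^{-1/2}e^{-c_0y^2}.
\]
The letter $R$ will denote any function with $\|R\|_{L^1}+\|R\|_{L^\infty}\ls\tau^{-1}$. Let $\bar\Pi=(\bar\Sigma,\bar q)$ be given by \eqref{NS} at $\bU$.

\begin{lemma}\label{L3}
The profile satisfies
\begin{gather*}
|\bU_x|\ls\omega+\tau^{-1},\qquad |\bU_t|+|\bar p_x|+|\bar u_x|+\|(\bar p_x,\bar u_x)\|^2\ls\tau^{-1},\\
\|\bU_x\|^3+\|\bU_x\|_{L^4}^2+\|(\bU_{xx},\bU_{xt})\|\ls\tau^{-3/4},\\
\bar v_t=\bar u_{1x}+R,\qquad\bar u_t+\bar p_xe_1=R,\qquad\bar\Sigma_x=R,\qquad\bar z_t=-\tfrac25\bar p^{-2/5}\bar q_x+R,\\
\bar v_t\ge-C\tau^{-1/2}\omega-|R|,\qquad|\bar z_t|\ls\tau^{-1/2}\omega,\qquad|\bar q_x|\ls\tau^{-1/2}\omega+|R| .
\end{gather*}
Also, $|\bar p-p^m|+|\bar p_x|\ls e^{-c\tau}$ for $|x|\le c\tau$.
\end{lemma}

\pf Let $w_0$ be the initial value of $w=w^\pm$. Along the characteristic $x=x_0+\tau w_0(x_0)$,
\[
w_x=\frac{w_0'}{1+\tau w_0'},\qquad w_{xx}=\frac{w_0''}{(1+\tau w_0')^3},\qquad|w_0''|\le2w_0' .
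\]
This gives the bounds of \cite{MN}: $0\le w_x\le\tau^{-1}$, $\|w_x\|_{L^1}\ls1$ and $w_{xx}=R$. In addition, $w$ approaches its end values, together with its derivatives, exponentially in the distance from the fan.

The two fans lie in $\pm x\ge2c\tau$, while the derivatives of $Z$ are $O(e^{-c|x|})$ for $|x|\ge c\tau$. Every interaction term between two different waves is therefore $O(e^{-c(\tau+|x|)})$.

It remains to consider each wave alone. A rarefaction wave solves the Euler equations exactly, it has $u^{(\pm)}_x\ge0$, and its dissipative terms are $O(|w_{xx}|+w_x^2)=R$. The contact wave satisfies the equations for $\bar v$ and $\bar z$ exactly, by \eqref{diff} and the choice of $u^c$. Its contributions to $\bar u_t$ and $\bar\Sigma_x$ are $O(\tau^{-1}\omega)=R$. The stated sizes follow by differentiating \eqref{profile}. \epf

The microscopic part of the profile is
\[
\bG=-L_{\bU}^{-1}(I-P_{\bU})(\bar b\bM_x).
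\]
It satisfies $\ell_{\bU}(\bG)=\bar\Pi$ and
\begin{equation}\label{Gbar}
|\bG|_1\ls|\bU_x|,\qquad\|\bG_t\|_1+\|\bG_x\|_1\ls\tau^{-3/4}.
\end{equation}
Let $\tG=G-\bG$, $\tilde\Pi=(\tilde\Sigma,\tilde q)=\Pi-\bar\Pi$ and $\psi=\tilde u_1$. By \eqref{fluid} and Lemma \ref{L3},
\begin{equation}\label{pert}
\begin{cases}
\tilde v_t=\psi_x+R,\qquad\tilde u_t+\tilde p_xe_1+\tilde\Sigma_x=R,\\[1mm]
\tilde z_t=-\frac25p^{-2/5}(\tilde q_x+\Sigma\cdot u_x)+O(\tau^{-1/2}\omega|\tilde p|)+R,\\[1mm]
\tilde p_t+\lambda^2\psi_x=-\frac2{3v}(\tilde q_x+\Sigma\cdot u_x)+O(\tau^{-1}|\tU|)+R .
\end{cases}
\end{equation}
The last line follows from the others because $p=(z/v)^{5/3}$. Define
\begin{gather*}
E=\|\tU\|_{H^1}^2+\|\tG\|^2+\|\tG_x\|^2,\qquad J=\tau^{-1/2}\int\omega|\tU|^2dx,\\
D=\|\tU_x\|^2+\|\tG\|_1^2+\|\tG_x\|_1^2+J,\qquad\mathcal N(t)=\sup_{[0,t]}E+\int_0^tD\,dt' .
\end{gather*}
The quantity $J$ is the critical term mentioned in the introduction. Let $\delta_1=t_0^{-1/4}$.

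\begin{proposition}[A Priori Estimates]\label{P}
There is $\chi_0>0$ with the following property. Let $F$ be a solution on $[0,t_1]$ in the class of Theorem \ref{T1}, and let $\delta>0$. If
\begin{equation}\label{ap}
\mathcal N(t_1)\le\delta^2,\qquad\chi:=\delta+\frac{\sqrt{E(0)}+\delta_1}{\delta}\le\chi_0,
\end{equation}
then $\mathcal N(t_1)\le\delta^2/2$.
\end{proposition}

We assume \eqref{ap} until the proposition is proved. Time integrals and suprema are taken over $[0,t_1]$. The symbol $o(\delta^2)$ stands for a quantity whose ratio to $\delta^2$ tends to $0$ with $\chi$, uniformly in $t_1$ and $F$. Put
\[
d=\sqrt D+\tau^{-3/4},\qquad r=\delta d+\tau^{-3/4}.
\]
Since $\delta\le\chi$ and $\delta_1\le\chi\delta$, we have $\tau^{-1/2}d+\tau^{-1}\ls r$. H\"older's inequality gives
\begin{equation}\label{time}
\int d^2dt\ls\delta^2,\qquad\int r^2dt\ls\chi^2\delta^2,\qquad\int\tau^{-1}(\delta d)^{1/2}dt\ls\delta_1\delta\le\chi\delta^2 .
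\end{equation}
Sobolev's inequality and Lemma \ref{L3} give
\begin{equation}\label{sob}
\begin{gathered}
\|\tU\|_{L^\infty}\ls\min\{\delta,(\delta d)^{1/2}\},\qquad\sup_x|\tG|\ls\delta,\qquad\sup_x|\tG|_1\ls d,\\
\|\omega\tU\|+\|\,|\bU_x|\,\tU\|\ls\sqrt J+\tau^{-1}\ls d .
\end{gathered}
\end{equation}
In particular $U\in\mathcal K$, and $\|(\tilde p_x,\tilde z_x)\|\ls\min\{\sqrt E,d\}$.

The next lemma shows that $\Pi-\Pi^{NS}$ is a sum of derivatives, up to a small error.

\begin{lemma}\label{L4}
We have
\[
\|\tilde\Pi\|_{H^1}+\|\tU_t\|\ls\min\{\delta,d\},\qquad\|\tilde\Sigma_x\|\ls\|\tG_x\|,\qquad\|\Sigma\cdot u_x\|_{L^1}\ls d^2+\tau^{-1}.
\]
Moreover,
\begin{equation}\label{CE}
\Pi=\Pi^{NS}+\Gamma_t+\Gamma'_x+r_1,
\end{equation}
where
\[
\|\Gamma\|_{H^1}\ls\min\{\sqrt E,d\},\quad\|\Gamma'\|\ls d,\quad\|(\Gamma_x,\Gamma'_x)\|\ls\|\tG_x\|_1+r,\quad\|r_1\|\ls r .
\]
\end{lemma}

\pf Since $G$ and $\bG$ are microscopic,
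\[
\tilde\Sigma=\int\xi_1\xi\,\tG\,d\xi,\qquad\tilde q=\frac12\int\xi_1|\xi|^2\tG\,d\xi-u\cdot\tilde\Sigma-\tilde u\cdot\bar\Sigma .
\]
Also $|\bar\Sigma|\ls|\bar u_x|$, so $|\Sigma\cdot u_x|\ls(|\tG|+|\bar u_x|)(|\tilde u_x|+|\bar u_x|)$. The first three estimates now follow from Lemma \ref{L3}, \eqref{pert} and \eqref{sob}.

As $M_t$ lies in the range of $P_U$ and $G_t$ is microscopic, \eqref{LB} gives
\begin{equation}\label{micro}
G_t+L_UG=-(I-P_U)(bM_x+bG_x)+Q(G,G).
\end{equation}
Apply $\mathcal X_U$ to this equation. We obtain \eqref{CE} with $\Gamma=-\mathcal X_U\tG$ and $\Gamma'=-\mathcal X_U(b\tG)$, and with
\[
|r_1|\ls(|U_t|+|U_x|)|\tG|_1+|G||G|_1+|\bG_t|_1+|\bG_x|_1 .
\]
We have $\|(|U_t|+|U_x|)|\tG|_1\|\ls\delta\sup_x|\tG|_1+\tau^{-1/2}\|\tG\|_1\ls r$, and $|G||G|_1\ls\delta|\tG|_1+|\bU_x|^2$. Together with \eqref{Gbar}, this bounds $r_1$. Differentiating $\Gamma$ and $\Gamma'$ gives their bounds in the same way. \epf

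\head{Estimates in the Contact Layer:}

We first estimate the acoustic part of $J$, namely
\[
J_a=\tau^{-1/2}\int\omega(\tilde p^2+\psi^2)\,dx .
\]
The weight $A$ below plays the role of the power of the temperature in \cite{HWW}.

\begin{lemma}\label{L5}
We have $\int J_a\,dt\ls\delta_1\delta^3$.
\end{lemma}

\pf Let $m=\bar\lambda^{-2}$ and $A=\exp\big(N\int_{-\infty}^x\omega\,dx'\big)$, so that $A_x=N\omega A$. Since $|m_x|\ls\omega+\tau^{-1}$, we can fix $N$, depending only on $U_\pm$, so that
\[
A_x\ge\omega,\qquad(Am)_x\ge\omega-C\tau^{-1}.
\]
We also have $1\le A\ls1$ and $|(Am)_t|\ls\tau^{-1}$. By \eqref{pert},
\[
\frac d{dt}\int Am\,\tilde p\psi\,dx=\frac12\int\big((Am)_x\tilde p^2+A_x\psi^2\big)dx+I,
\]
where
\begin{align*}
I={}&\int\tilde\Sigma_1(Am\tilde p)_x\,dx+\int\tilde q\Big(\frac{2Am\psi}{3v}\Big)_xdx-\int Am(\lambda^2-\bar\lambda^2)\psi\psi_x\,dx\\
&+\int O\big(|\Sigma\cdot u_x|+\tau^{-1}|\tU|+|R|\big)|\tU|\,dx .
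\end{align*}
By \eqref{sob} and Lemma \ref{L4},
\[
|I|\ls d^2+(\delta d)^{3/2}+\tau^{-1}\delta^2+\tau^{-1}(\delta d)^{1/2}.
\]
Multiply the identity by $\tau^{-1/2}\le\delta_1^2$ and integrate in time. The cubic term contributes at most a constant times
\[
\delta^{3/2}\Big(\int d^2dt\Big)^{3/4}\Big(\int\tau^{-2}dt\Big)^{1/4}\ls\delta_1\delta^3 .
\]
All other terms, including the boundary terms, contribute $O(\delta_1^2\delta^2+\delta_1^3\delta)$. Since $\delta_1\le\delta$, the lemma follows. \epf

The remaining components $\tilde z$, $u_2$ and $u_3$ do not leave the layer, and we use their diffusion instead.

\begin{lemma}\label{L6}
We have $\int J\,dt\ls\chi\delta^2$.
\end{lemma}

\pf \emph{Step 1: scalar equations.} Let $\gamma=(\bar p/p^m)^{4/5}$. We claim that each $h\in\{\tilde z,u_2,u_3\}$ satisfies
\begin{equation}\label{h}
h_t=\big(\gamma(\alpha h_x+\beta h)+\Xi_t+\Xi'_x+r_2\big)_x+g_1+g_2 ,
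\end{equation}
where
\[
\alpha=\frac{k}{2\sqrt Z},\quad\beta=\alpha_x\quad\text{for }h=\tilde z,\qquad\quad
\alpha=\frac{\mu_0(p^m)^{4/5}}{\sqrt Z},\quad\beta=0\quad\text{for }h=u_2,u_3,
\]
and
\begin{equation}\label{herr}
\begin{gathered}
\|\Xi_x\|\ls\min\{\sqrt E,d\},\qquad\|\Xi'\|\ls d,\qquad\|r_2\|\ls r+\sqrt{J_a},\\
\|g_1\|_{L^1}\ls d^2+\tau^{-1},\qquad|g_2|\ls\tau^{-1/2}\omega|\tilde p| .
\end{gathered}
\end{equation}
For $h=u_i$ this follows from $u_{it}=-\Sigma_{ix}$ and \eqref{CE}, since $\sqrt\theta/v=p^{4/5}z^{-1/2}$. In this case $\Xi=-\Gamma_i$, $\Xi'=-\Gamma'_i$ and $g_1=g_2=0$.

For $h=\tilde z$, we have $\|p_x\tilde q\|_{L^1}\ls d^2+\tau^{-1}$. Hence \eqref{pert} gives
\[
\tilde z_t=-\tfrac25(p^{-2/5}\tilde q)_x+g_1+g_2 .
\]
Replacing $p$ by $\bar p$ in this flux costs $O(r)$ in $L^2$. Next,
\[
-q^{NS}=2\kappa_0p^{6/5}(\sqrt z)_x+\tfrac25\kappa_0p^{1/5}\sqrt z\,p_x .
\]
Taylor's formula yields
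\[
-\tfrac25\bar p^{-2/5}(q^{NS}-\bar q)=\gamma(\alpha\tilde z)_x+B\tilde p_x+O\big(|\tU||\tU_x|+\omega|\tU|^2+\tau^{-1}|\tU|+\omega|\tilde p|\big),
\]
with $B=\frac4{25}\kappa_0\bar p^{-1/5}\sqrt Z$. The error is $O(r+\sqrt{J_a})$ in $L^2$. Now insert $\tilde p_x=-\psi_t-\tilde\Sigma_{1x}+R$ and the fourth component of \eqref{CE}. This gives \eqref{h} with
\[
\Xi=-B\psi-\tfrac25\bar p^{-2/5}\Gamma_4,\qquad\Xi'=-B\tilde\Sigma_1-\tfrac25\bar p^{-2/5}\Gamma'_4 .
\]
The terms in which a derivative falls on $B$ or $\bar p$ are $O(\tau^{-1}+\tau^{-1/2}d)=O(r)$ in $L^2$. This proves the claim.

\emph{Step 2: supersolutions.} In each case there is a smooth function $\sigma(y)$, bounded above and below by positive constants and with derivatives of Gaussian decay, such that
\begin{equation}\label{super}
\sigma_t-(\alpha\sigma_x+\beta\sigma)_x\ge c\,\tau^{-1}\mathbf 1_{\{|y|\le1\}} .
\end{equation}
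If $\beta=0$, take
\[
\sigma=1+e^{-H},\qquad H(y)=\int_0^y\frac{s\,ds}{2\alpha(s)} .
\]
The left side of \eqref{super} then equals $e^{-H}/2\tau$. This also covers $h=\tilde z$ when $z_-=z_+$.

In the remaining case, take
\[
\sigma=4Z+yZ'+K|Z'| .
\]
Equation \eqref{diff} is invariant under $z\mapsto s^4z(t,sx)$ and under translations. Therefore $4Z+yZ'$ and $\tau^{-1/2}Z'$ solve its linearization $h_t=(\alpha h)_{xx}$. Since $Z'$ has a strict sign, the left side of \eqref{super} equals $K|Z'|/2\tau$. Finally, $\sigma\ge4Z-(|y|-K)_+|Z'|\ge3Z$ if $K$ is fixed large enough.

By the last assertion of Lemma \ref{L3}, \eqref{super} remains true up to an error $O(e^{-c\tau})$ when $\alpha\sigma_x+\beta\sigma$ is multiplied by $\gamma$.

\emph{Step 3: filtering.} Let $l=\chi^{-1/2}$, so that $1\le l\le\sqrt\tau$. Fix a smooth even probability density supported in $[-1,1]$, and let $(\cdot)_l$ denote convolution in $x$ with its dilation by $l$. Then
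\[
\|\partial_xg_l\|\ls l^{-1}\|g\|,\qquad\|g-g_l\|\ls l\|g_x\|,\qquad\|(fg)_l-fg_l\|\ls l\|f_x\|_{L^\infty}\|g\| .
\]
Put $\hat h=(h-\Xi_x)_l$. We have $|(\gamma\alpha)_x|+|\beta|\ls\tau^{-1/2}$ and $|(\gamma\beta)_x|\ls\tau^{-1}$. Hence \eqref{h} and \eqref{herr} give
\[
\hat h_t=\big(\gamma(\alpha\hat h_x+\beta\hat h)+r_3\big)_x+(g_1+g_2)_l,\qquad\|r_3\|\ls l^{-1}d+l\,r+\sqrt{J_a}.
\]
The gain $l^{-1}$ comes from the terms $\partial_x(\Xi_x)_l$ and $\partial_x\Xi'_l$. By \eqref{time} and Lemma \ref{L5}, $\int\|r_3\|^2dt\ls\chi\delta^2$. We also have $\|\hat h\|\ls\sqrt E$ and $\|\hat h_x\|\ls\min\{\delta,d\}$.

\emph{Step 4: relative entropy.} For $\varphi=\hat h/\sigma$, integration by parts gives
\begin{align*}
\frac d{dt}\int\sigma\varphi^2dx&+2\int\gamma\alpha\sigma\varphi_x^2\,dx+\int\Big(\sigma_t-\big(\gamma(\alpha\sigma_x+\beta\sigma)\big)_x\Big)\varphi^2dx\\
&=-2\int r_3\varphi_x\,dx+2\int(g_1+g_2)_l\,\varphi\,dx .
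\end{align*}
By Step 2, the last two terms on the left are at least $c\Phi^2-Ce^{-c\tau}\delta^2$, where
\[
\Phi^2=\|\varphi_x\|^2+\tau^{-1}\int_{|y|\le1}\varphi^2dx .
\]
Comparing $\varphi(x)$ with its mean over $|y|\le1$ shows that
\begin{equation}\label{pt}
|\varphi|\ls\tau^{1/4}(1+|y|)^{1/2}\,\Phi .
\end{equation}
The same bound holds for $|\varphi|_l$, because $l\le\sqrt\tau$. It follows that
\[
\Big|\int(g_2)_l\,\varphi\,dx\Big|\ls\sqrt{J_a}\,\Phi,\qquad\Big|\int(g_1)_l\,\varphi\,dx\Big|\ls\delta d^2+\tau^{-1}(\delta d)^{1/2}.
\]
We absorb $\Phi$ and integrate in time. Using $E(0)\le\chi^2\delta^2$, \eqref{time} and Lemma \ref{L5}, we obtain $\int\Phi^2dt\ls\chi\delta^2$. By \eqref{pt},
\[
\tau^{-1/2}\int\omega h^2dx\ls\Phi^2+\tau^{-1}\|h-\hat h\|^2\ls\Phi^2+\tau^{-1}l^2d^2 ,
\]
and the time integral of the right side is $O(\chi\delta^2)$. Since $|\tU|\ls|(\tilde p,\psi,\tilde z,u_2,u_3)|$, this and Lemma \ref{L5} finish the proof. \epf

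\head{Derivative Estimates:}

\begin{lemma}\label{L7}
We have $\sup\big(\|\tU_x\|^2+\|\tG_x\|^2\big)+\int\|\tG_x\|_1^2dt=o(\delta^2)$.
\end{lemma}

\pf In Eulerian coordinates, $\mathcal D=\partial_t+b\partial_x$ and $\rho\partial_x$ are $\partial_t+\xi_1\partial_X$ and $\partial_X$. In particular they commute. Since $Q(\bM,\bM_x)=0$, the function $f=\rho(F-\bM)_x$ satisfies
\begin{equation}\label{f}
\mathcal Df+L_{\bU}f=2Q(F-\bM,f)+2\rho\,Q(F-\bM,\bM_x)-\rho(\mathcal D\bM)_x .
\end{equation}
We have $F-\bM=(M-\bM)+\bG+\tG$. Therefore $\|f\|\ls\delta$ and $\|f\|_1\ls d$. By \eqref{bil}, \eqref{sob} and Lemma \ref{L3}, the three terms on the right of \eqref{f} have $\|\cdot\|_{-1}$ norms bounded by constant multiples of
\[
\delta\|f\|_1+\|f\|\sup_x|\tG|_1\ls r,\qquad\sqrt J+r,\qquad\tau^{-3/4}+\tau^{-1/2}d\ls r,
\]
respectively.

Let $W=W_{\bU,\Lambda}$. By \eqref{W}, $|\mathcal DW|\le C_\Lambda\tau^{-1/2}\jx W$. Multiply \eqref{f} by $vWf$ and integrate, using $v_t+(vb)_x=0$. This step is justified in Eulerian coordinates by mollifying in $X$ and truncating in $\xi$. Lemma \ref{L2} gives
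\begin{equation}\label{fen}
\frac d{dt}\iint vWf^2d\xi dx+c\,\|(I-P_{\bU})f\|_1^2\le Ce_\Lambda d^2+C_\Lambda d\,(\sqrt J+r),
\end{equation}
where $c$ and $C$ do not depend on $\Lambda$. Since $\|f(0)\|\ls\chi\delta$, we deduce from \eqref{W}, \eqref{time} and Lemma \ref{L6} that
\[
\sup\|f\|^2+\int\|(I-P_{\bU})f\|_1^2dt\le\big(Ce_\Lambda+C_\Lambda\chi^{1/2}\big)\delta^2 .
\]
Choosing first $\Lambda$ large and then $\chi$ small shows that the left side is $o(\delta^2)$.

Taking moments of $f$ gives $\|\tU_x\|\ls\|f\|+\tau^{-1/2}$, and then $\|\tG_x\|\ls\|f\|+\tau^{-1/2}$. Here $\tau^{-1/2}\le\chi\delta$. Finally,
\[
v(I-P_{\bU})f=G_x+(P_U-P_{\bU})M_x ,
\]
so $\|\tG_x\|_1\ls\|(I-P_{\bU})f\|_1+\delta d+\tau^{-3/4}$. The lemma follows. \epf

\head{Basic Estimates:}

\begin{lemma}\label{L8}
We have $\sup\|\tU\|^2+\int\|\tU_x\|^2dt=o(\delta^2)$.
\end{lemma}

\pf We use the relative entropy, as is usual for rarefaction waves \cite{KMN}. Let $S=\frac52\ln z$. Then $\theta=v^{-2/3}e^{2S/3}$ and $p=v^{-5/3}e^{2S/3}$ are strictly convex functions of $(v,S)$. Denote by $\theta(U|\bU)$ and $p(U|\bU)$ their first-order Taylor remainders at $(\bar v,\bar S)$. The function
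\[
\eta=\tfrac32\theta(U|\bU)+\tfrac12|\tilde u|^2
\]
is comparable to $|\tU|^2$. From $\frac32d\theta=\theta\,dS-p\,dv$ we get
\[
\eta_t=-\tilde p\,\tilde v_t+\tilde\theta\,\tilde S_t+\tilde u\cdot\tilde u_t-\bar v_t\,p(U|\bU)+\bar S_t\,\theta(U|\bU).
\]
By Lemma \ref{L3} and $p(U|\bU)\ge0$, the last two terms are at most $C(\tau^{-1/2}\omega+|R|)|\tU|^2$. By \eqref{pert},
\[
\tilde S_t=-\theta^{-1}(\tilde q_x+\Sigma\cdot u_x)+O(\tau^{-1/2}\omega|\tU|)+R .
\]
With $V=(\tilde u,\tilde\theta/\theta)$, it follows that
\begin{equation}\label{ent}
\frac d{dt}\int\eta\,dx\le\int\tilde\Pi\cdot V_x\,dx+C\big(J+\delta d^2+\tau^{-1}(\delta d)^{1/2}\big).
\end{equation}

We have $V_x=(\tilde u_x,\bar\theta\tilde\theta_x/\theta^2)+O(|\bU_x||\tU|)$ and $\|(V_t,V_x)\|\ls d$. Insert \eqref{CE} into \eqref{ent}. By \eqref{NS},
\[
\int(\Pi^{NS}-\bar\Pi)\cdot V_x\,dx\le-c\|(\tilde u_x,\tilde\theta_x)\|^2+C(J+r^2).
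\]
For the other terms we use
\[
\int\Gamma_t\cdot V_x\,dx=\frac d{dt}\int\Gamma\cdot V_x\,dx+\int\Gamma_x\cdot V_t\,dx .
\]
By Lemma \ref{L4}, they contribute at most $\frac d{dt}\int\Gamma\cdot V_x\,dx+Cd(\|\tG_x\|_1+r)$. By Lemma \ref{L7},
\[
\Big|\int\Gamma\cdot V_x\,dx\Big|\ls\delta\big(\|\tU_x\|+\tau^{-1/2}\big)=o(\delta^2).
\]
Integrating \eqref{ent}, and using \eqref{time} and Lemmas \ref{L6} and \ref{L7}, we obtain
\begin{equation}\label{ut}
\sup\|\tU\|^2+\int\|(\tilde u_x,\tilde\theta_x)\|^2dt=o(\delta^2).
\end{equation}

To recover the last derivative, multiply $\psi_t+\tilde p_x+\tilde\Sigma_{1x}=R$ by $\tilde p_x$. This gives
\[
\frac d{dt}\int\psi\tilde p_x\,dx+\|\tilde p_x\|^2=-\int\psi_x\tilde p_t\,dx+\int(R-\tilde\Sigma_{1x})\tilde p_x\,dx\ls d\big(\|\psi_x\|+\|\tG_x\|+r\big).
\]
Hence $\int\|\tilde p_x\|^2dt=o(\delta^2)$, by \eqref{ut} and Lemma \ref{L7}. Since $\|\tilde v_x\|\ls\|(\tilde p_x,\tilde\theta_x)\|+\sqrt J+r$, the proof is complete. \epf

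\begin{lemma}\label{L9}
We have $\sup\|\tG\|^2+\int\|\tG\|_1^2dt=o(\delta^2)$.
\end{lemma}

\pf By \eqref{micro},
\begin{align*}
\tG_t+L_{\bU}\tG={}&-\big[(I-P_U)(bM_x)+L_U\bG\big]+(L_{\bU}-L_U)\tG\\
&-(I-P_U)(bG_x)+Q(G,G)-\bG_t .
\end{align*}
The bracket vanishes when $(U,U_x)=(\bU,\bU_x)$, so its $Y_{-1}$ norm is $O(|\tU_x|+|\bU_x||\tU|)$. The $\|\cdot\|_{-1}$ norm of the whole right side is therefore at most $C(\|\tU_x\|+\|\tG_x\|_1+\sqrt J+r)$.

Multiply by $W\tG$ with $W=W_{\bU,\Lambda_0}$. Since $\tG$ is microscopic and $|W_t|\ls\tau^{-1}W$, Lemma \ref{L2} gives
\[
\frac d{dt}\iint W\tG^2d\xi dx+c\|\tG\|_1^2\ls\|\tU_x\|^2+\|\tG_x\|_1^2+J+r^2 .
\]
Integrate in time and apply Lemmas \ref{L6}--\ref{L8}. \epf

\noindent\textbf{Proof of Proposition \ref{P}.} Lemmas \ref{L6}--\ref{L9} cover every term of $\mathcal N$. Thus $\mathcal N(t_1)=o(\delta^2)$, and this is at most $\delta^2/2$ if $\chi_0$ is small. \epf

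\head{Global Existence:}

Local solutions are constructed in Eulerian coordinates, where the equation is semilinear.

\begin{lemma}\label{L10}
There are $\delta_*,t_*>0$ with the following property. Let $M^0=M_{U^0(X)}$, where $U^0$ takes values in $\mathcal K$ and $\|U^0_X\|_{H^1}\le1$. If $F_0\ge0$ and $\|F_0-M^0\|_{H^1(\R;Y)}\le\delta_*$, then \eqref{BE} has a unique solution with $F(0)=F_0$ and
\[
h=F-M^0\in C([0,t_*];H^1(\R;Y))\cap L^2(0,t_*;H^1(\R;Y_1)).
\]
This solution is nonnegative, and $\sup_{t,X}|h|\ls\delta_*$.
\end{lemma}

\pf Denote the norm of the above space by $[\,\cdot\,]$. Since $K_{U^0}$ is bounded on $Y$, the linear equation
\[
h_t+\xi_1h_X+L_{U^0}h=H
\]
can be solved along characteristics. The energy estimate in $Y$ reads
\[
\frac d{dt}\|h\|^2+c\|h\|_1^2\ls\|h\|^2+\|H\|_{-1}^2 .
\]
Differentiation in $X$ produces the extra source $2Q(M^0_X,h)$, which is $O(\|h\|_1)$ in $\|\cdot\|_{-1}$. For $t_*\le1$ we obtain
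\[
[h]\ls\|h(0)\|_{H^1(\R;Y)}+\|H\|_{L^2(0,t_*;H^1(\R;Y_{-1}))} .
\]
The nonlinear problem corresponds to $H=Q(h,h)-\xi_1M^0_X$. In the last norm, $Q(h,h')$ is $O([h][h'])$ by \eqref{bil}, and $\xi_1M^0_X$ is $O(\sqrt{t_*})$. For small $\delta_*$ and $t_*=\delta_*^2$, we thus have a contraction on a ball of radius $C\delta_*$. Any other solution in the class stays in this ball by continuity, which gives uniqueness.

Let $F_\pm=\max\{\pm F,0\}$. Then $\nu[F]\ge c\jx$, $F_+\le M^0+|h|$ pointwise in $\xi$, and
\[
(\partial_t+\xi_1\partial_X+\nu[F])F_-\le2Q^+(F_+,F_-).
\]
Recall that $Q^+(M^0,\cdot)$ is bounded on $Y$. With \eqref{bil}, this gives
\[
\frac d{dt}\|F_-\|^2\ls\big(1+\sup_X|h|_1^2\big)\|F_-\|^2 .
\]
The coefficient is integrable in time, so $F_-=0$. \epf

\noindent\textbf{Proof of Theorem \ref{T1}.} As long as $\rho$ is bounded above and below, $X\mapsto x(t,X)$ is a $C^1$ diffeomorphism with derivative $\rho$. It preserves the $H^1$ norms up to constants. By \eqref{Gbar}, each of $\sqrt E$ and $\|F-\bM\|_{H^1(\R;Y)}$ is at most a constant times the sum of the other and $\delta_1$, provided these quantities are small. Set
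\[
\delta=\frac2{\chi_0}\big(\sqrt{E(0)}+\delta_1\big).
\]
If $\delta_0$ is small and $T_0$ is large, then $\delta\le\chi_0/2$ and the second condition in \eqref{ap} holds. We may assume $\chi_0\le1$, so that $\mathcal N(0)\le\delta^2/4$.

Suppose the solution exists up to a time $t_1\ge0$ with $\mathcal N(t_1)\le\delta^2$. Take $U^0(X)=\bU(t_1,x(t_1,X))$. Then
\[
U^0_X=\rho\bU_x,\qquad U^0_{XX}=\rho^2\bU_{xx}+\rho_X\bU_x .
\]
For small $\delta$ the hypotheses of Lemma \ref{L10} hold, and the solution extends to $t_1+t_*$. The function $\mathcal N$ is continuous, so Proposition \ref{P} shows that it never reaches $\delta^2$. Hence the solution is global, nonnegative and unique, and \eqref{bound} holds.

Finally, consider $\iint vWf^2d\xi dx$ with $\Lambda=\Lambda_0$. It is at most $Cd^2$, and by \eqref{fen} its time derivative is also at most $Cd^2$. Since $d^2\in L^1(0,\infty)$, it tends to zero. The inequality $\sup_x|F-\bM|^2\ls\|F-\bM\|\,\|f\|$ now gives \eqref{conv}. \epf

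\section{Small Knudsen Number}

We first compare the profile with the inviscid waves. Let $w=w^\pm$, and let $w^E(s)$ be the point nearest to $s$ in the closed interval between the end values of $w$. The centered rarefaction wave of Burgers' equation is $w^E(x/t)$.

On the characteristic $x=x_0+\tau w$ we have $|w-w^E(x/\tau)|\le|x_0|/\tau$. If $|x_0|\ge\ln\tau$, then both $w$ and $w^E(x/\tau)$ lie within $O(\tau^{-2})$ of the same end value. Moreover, $|w^E(x/\tau)-w^E(x/t)|\ls t_0/t$. Since $|u^c|\ls\tau^{-1/2}$, we conclude that
\begin{equation}\label{inv}
\sup_x\big|(\bar p,\bar u)(t,x)-(p^E,u^E)(x/t)\big|\ls\tau^{-1/2}+\frac{t_0}{t}.
\end{equation}

\noindent\textbf{Proof of Corollary \ref{C1}.} We have $\sup_x|Z(x/\sqrt\tau)-Z(x/\sqrt t)|\to0$ as $t\to\infty$. Combine this with \eqref{conv} and \eqref{inv}. \epf

\noindent\textbf{Proof of Theorem \ref{T2}.} Apply Theorem \ref{T1} with $t_0=\eps^{-4/5}$ and $F_0=\bM(0)$, and put $F^\eps(t,x)=F(t/\eps,x/\eps)$. In the new variables the initial profile has width $O(\eps t_0)=O(\eps^{1/5})$, so the initial values converge as stated.

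By \eqref{bound}, $\sup_{t,x}|F-\bM|\ls t_0^{-1/4}=\eps^{1/5}$. For $t\ge h$, the right side of \eqref{inv} at time $t/\eps$ is at most $C_h\eps^{1/5}$. If also $|x|\ge h\sqrt t$, then
\[
y^2=\frac{x^2}{\eps t+\eps^{6/5}}\ge\frac{c_h}{\eps},
\]
so $\bar z$ differs from $z_\pm$ by $O(e^{-c_h/\eps})$ for $\pm x>0$. Adding the three errors proves the theorem. \epf

\noindent\textbf{Proof of Theorem \ref{T3}.} Take $t_0=\eps^{-2}$ and $F_0=\bM(0)$, and put $F^\eps(t,x)=F(t/\eps^2,x/\eps)$. In the new variables, $\tau=(1+t)/\eps^2$, $y=x/\sqrt{1+t}$, and the profile is $(v^D,\eps u^De_1,\theta^D)$. Since $\delta_1=\eps^{1/2}$, the first estimate follows from \eqref{bound}.

In the proof of Theorem \ref{T1} we now have $\delta\ls\delta_1$. Lemma \ref{L5} therefore gives
\[
\int_0^\infty J_a\,dt\ls\delta_1^4=\eps^2
\]
in the original variables. After the change of variables, the part of this integral that contains $\psi$ equals
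\[
\eps^{-1}\int_0^\infty\!\!\int_\R\frac{e^{-c_0x^2/(1+t)}}{1+t}\,|u_1^\eps-\eps u^D|^2dxdt .
\]
Dividing by $\eps$ gives the second estimate. \epf

\end{document}
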